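\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\El}{\operatorname{E}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\lend}{{\vdash}}
\newcommand{\rend}{{\dashv}}

\begin{document}

\title{Finitely presented simple characteristic quotients}
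\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every non-abelian free group of finite rank has a characteristic quotient that is infinite, simple and finitely presented. This answers a question of Coulon and Fournier-Facio. The quotient can be chosen to have property (T) and to contain any given finitely generated group with solvable word problem, and the same holds for surface groups. These results come from a general construction of finitely presented simple quotients of groups with a computable form of negative curvature.
\end{abstract}

\section{Introduction}

A quotient $\Gamma/N$ is \emph{characteristic} when every automorphism of $\Gamma$ preserves $N$. In response to a question of Wiegold \cite[Question 6.45]{kourovka}, Coulon and Fournier-Facio proved that the free group $F_n$, for $n\geq2$, has continuum many infinite simple characteristic quotients \cite{CFF}. The groups given by their small cancellation construction are not finitely presentable, and they asked whether a finitely presentable example exists \cite[Question 6.2]{CFF}. We show that it does.

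\begin{theorem}
\label{intro:answer}
For every $n\geq2$ there is a characteristic subgroup $N<F_n$ such that $F_n/N$ is infinite, simple and finitely presented.
\end{theorem}

The question lies close to one whose answer is expected to be negative: Lubotzky conjectured that $F_n$ has no \emph{finite} simple characteristic quotient when $n\geq3$ \cite{lubotzky}. (For $n=2$ such quotients exist \cite{CLT}.) It is also out of reach of the method of \cite{CFF}. After finitely many steps of that method the group is still acylindrically hyperbolic, and so is not simple.

\medskip

The simple characteristic quotients of \cite{CFF} can be made to contain any countable group. A finitely presented simple group has solvable word problem, and we prove that this is the only new restriction on finitely generated subgroups.

\begin{theorem}[Theorem \ref{thm:answer}]
\label{intro:strong}
Let $\Gamma$ be a non-abelian free group of finite rank, or the fundamental group of a closed orientable surface of genus at least $2$. Let $L$ be a finitely generated group with solvable word problem. Then $\Gamma$ has a characteristic quotient that is finitely presented, infinite, simple and $2$-generated, has property (T), and contains $L$. The quotient map can be chosen to be injective on any given finite set.
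\end{theorem}

That $L$ embeds in \emph{some} finitely presented simple group is the Boone--Higman conjecture, recently proved in \cite{openai}. We do not use that result, and we claim no novelty for it. The new point is that the simple group can be required to be a \emph{quotient} of a prescribed group. Following \cite{CFF}, the group that we prescribe is $\Aut(\Gamma)$.

\medskip

An acylindrically hyperbolic group with no non-trivial finite normal subgroup contains a free subgroup $H$ of rank $2$ whose cosets satisfy the projection axioms of Bestvina--Bromberg--Fujiwara \cite{BBF,DGO}. Our general result applies when these projections can be computed (Definition \ref{def:proj}).

\begin{theorem}[Theorem \ref{thm:general}]
\label{intro:general}
Let $G$ be a finitely generated group with a computable projection onto a free subgroup of rank $2$. Then every finitely generated group with solvable word problem embeds in a finitely presented infinite simple quotient of $G$.
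\end{theorem}

We verify the hypothesis for $\Aut(F_n)$ and for mapping class groups. For $\Aut(F_n)$ we use a quantitative form of the persistence of long intersections, discovered by Genevois and Horbez \cite{GH}.

\begin{remark}
Some algorithmic hypothesis is needed. Miller constructed a non-trivial finitely presented group $M$ all of whose non-trivial quotients have unsolvable word problem \cite{miller}. The group $M*M$ is finitely presented and acylindrically hyperbolic, but it has no finitely presented simple quotient.
\end{remark}

To prove Theorem \ref{intro:general} we add relations to the algebra $\mathbb F_2[G]$, rather than to $G$. Section \ref{s:sc} builds a basis of this algebra in which infinitely many elements can be assigned arbitrary values. Section \ref{s:algebra} uses this freedom to produce a finitely presented simple quotient $R$. Section \ref{s:units} shows that $G$ maps onto the group of units $R^\times$, and that this group is finitely presented and simple.

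Several ingredients have a history. Our basis rests on a property going back to Cohen and Lyndon \cite{CL}; a different small cancellation theory for rings is developed in \cite{AKPR}. Making an algebra simple by rewriting is due to Bokut \cite{bokut}, the analogue for algebras of Higman's embedding theorem to Belyaev \cite{belyaev}, and killing $K$-theory by infinite sums to Wagoner \cite{wagoner}. For the use of rings around the Boone--Higman conjecture, compare \cite{CK,openai}. The result closest to Section \ref{s:units} is Khanh's theorem that the unit group of the binary Leavitt algebra over $\mathbb F_2$ is finitely presented \cite{khanh}.

\medskip

Two open questions are discussed in the last section.

\section{Small cancellation in group algebras}
\label{s:sc}

Throughout, $k=\mathbb F_2$, and algebras are associative and unital. An algorithm may depend on finitely many constants, even if we do not say how to find them.

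\subsection{Computable projections}

\begin{definition}
\label{def:proj}
Let $G$ be finitely generated, and let $H<G$ act freely and cocompactly on a simplicial tree $T$. Let $\pi$ be an $H$-equivariant map that assigns to each coset $X\in G/H$, $X\neq H$, a non-empty finite set of vertices of $T$. For $Y=yH$ and $X,Z\neq Y$, put
\[d_Y(X,Z)=\diam\big(\pi(y^{-1}X)\cup\pi(y^{-1}Z)\big).\]
We call $\pi$ a \emph{projection onto $H$}, with constant $\theta>0$, if the following hold.
\begin{enumerate}
\item[(P0)] $d_Y(X,X)\leq\theta$.
\item[(P1)] $\min\{d_Y(X,Z),d_X(Y,Z)\}\leq\theta$ for distinct $X,Y,Z$.
\item[(P2)] Given $X$ and $Z$, only finitely many $Y$ satisfy $d_Y(X,Z)>\theta$.
\end{enumerate}
The projection is \emph{computable} if $G$ has solvable word problem and there is an algorithm that does the following. Given $g\in G$, it decides whether $g\in H$. If $g\notin H$, it returns $\pi(gH)$ and a finite list of cosets that includes every $Y$ with $d_Y(H,gH)>\theta$.
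\end{definition}

The choice of $T$ is immaterial, since any two such trees are equivariantly quasi-isometric. The functions $d_Y$ are $G$-invariant and satisfy the triangle inequality. We first pass to a subgroup whose non-trivial elements move points much further than $\theta$.

\begin{lemma}
\label{lem:thin}
Suppose that $G$ has a computable projection onto a free subgroup $H$ of rank $2$. Let $B\subset G\setminus\{1\}$ be finite and let $\Lambda>0$. There are a free subgroup $F<H$ of rank $4$, a computable projection onto $F$ with some constant $\theta$, and an element $h\in H\setminus F$, with the following properties. Write $o$ for the trivial coset in $G/F$.
\begin{enumerate}[(1)]
\item $d_o(X,fX)\geq\Lambda\theta$ for all $X\neq o$ and $f\in F\setminus\{1\}$.
\item $d_o(h^{-1}o,fho)\geq\Lambda\theta$ for all $f\in F$.
\item If $b\in B\cup\{h\}$, then $bo\neq o$ and $d_Y(o,bo)\leq\theta$ for all $Y\neq o,bo$.
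\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be the Cayley tree of $H$ for a basis $a,c$. For a large integer $s$, let $F$ be the subgroup freely generated by
\[W_j=a^{js+1}c\,a^{js+2}c\cdots a^{js+s}c,\qquad j=1,\dots,4,\]
and let $T_F\subset T$ be its minimal subtree, which contains $1$. In the labelled graph $T_F/F$, a word $ca^mc$ labels at most one path, and every reduced path of length $p=20s$ contains such a word or its inverse. Hence $T_F\cap uT_F$ has diameter at most $p$ for every $u\in H\setminus F$. Let $h$ be the first half of $W_1$. For large $s$, the girth of $T_F/F$ and the distance in this graph from $1$ to $h$ are both at least $s^2/4$. We also assume that $p$ exceeds the constant of the given projection $\pi$.

For $Y=yF$ write $\hat Y=yH$. The coset $\hat Y$ spans a copy $yT$ of $T$, which contains the subtree $T_Y=yT_F$. The \emph{shadow} of $X\in G/F$ in $yT$ is $T_X$ if $\hat X=\hat Y$, and is $y\pi(y^{-1}\hat X)$ otherwise. We project $X$ to $Y$ by taking the nearest point projection of this shadow to $T_Y$. The result has diameter at most $p$. So for any points $x,z$ in the shadows of $X,Z$ we have
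\begin{equation}
\label{eq:shadow}
d_Y(X,Z)\leq 2p+\operatorname{length}([x,z]\cap T_Y).
\end{equation}
Moreover $d_Y(X,Z)\leq d_{\hat Y}(\hat X,\hat Z)$ when $\hat Y\neq\hat X,\hat Z$. We take $\theta=3p$.

If $\hat X\neq\hat Y$, then (P1) follows from (P0) and (P1) for $H$. If $\hat X=\hat Y$, choose $z$ in the shadow of $Z$. Either $z$ projects to $T_Y$ inside the projection of $T_X$, or the geodesic from $z$ to $T_X$ meets $T_Y$. In the second case $z$ projects to $T_X$ inside the projection of $T_Y$. This gives (P1). For (P2), only finitely many $\hat Y$ can occur. In each of them $T_Y$ must contain an edge of $[x,z]$, by \eqref{eq:shadow}, and an edge lies in finitely many translates of $T_F$. All of this is effective, so the projection is computable.

Properties (1) and (2) hold once $s^2/4\geq\Lambda\theta$; for (2), note that $1\in T_F\cap h^{-1}T_F$ and $h\in T_F\cap hT_F$. The shadows of $o$ and $ho$ always meet, which gives (3) for $h$. For $b\in B$, the distance between the shadows of $o$ and $bo$ is bounded independently of $s$ and $\hat Y$, and $b\notin F$ for large $s$. So (3) follows from \eqref{eq:shadow}.
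\end{proof}

\subsection{Short representatives}

We use the following facts about projection complexes. Write $F_Y$ for the stabilizer of $Y\in G/F$, and $N$ for the normal closure of $F$ in $G$.

\begin{theorem}[{\cite[Section 3]{BBF}, \cite[Theorem 1.6]{CMM}, \cite[Proposition 3.2]{CM}}]
\label{thm:spin}
There are absolute constants $C\geq1$ and $\Lambda\geq1000C$ with the following property. Given a projection onto $F<G$, rescale the functions $d_Y$ so that $\theta=1$. Then $G/F$ is the vertex set of a connected $G$-invariant graph such that:
\begin{enumerate}
\item[(a)] distinct vertices $X,Z$ are adjacent if $d_Y(X,Z)\leq1$ for all $Y\neq X,Z$;
\item[(b)] if $d_Y(X,Z)>C$, then every geodesic from $X$ to $Z$ passes through $Y$.
\end{enumerate}
If in addition $d_Y(X,rX)\geq\Lambda$ for all $X\neq Y$ and $r\in F_Y\setminus\{1\}$, then:
\begin{enumerate}
\item[(c)] $N$ is the free product of the groups $F_Y$, where $Y$ runs over a set of representatives of the $N$-orbits in $G/F$;
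\item[(d)] there is a function $c$ from $N$ to a well-ordered set, constant on conjugacy classes of $N$, as follows. If $n\in N$ and $nX\neq X$, there are $Y$ and $r\in F_Y$ with $c(rn)<c(n)$, such that $Y\in\{X,nX\}$ or $d_Y(X,nX)>\Lambda/10$.
\end{enumerate}
\end{theorem}

The constants in these references depend only on $\theta$ and on the threshold that defines the edges; see the formulas in the proofs of \cite[Lemma 2.1 and Proposition 3.2]{CM}. This is why they are absolute after rescaling.

From now until the end of Section \ref{s:algebra}, fix $G,H,B$ as in Lemma \ref{lem:thin}. Let $F=\br{W_1,\dots,W_4}$ and $h$ be given by that lemma, for the constant $\Lambda$ above, and rescale so that $\theta=1$. The \emph{length} $|g|$ of $g\in G$ is the distance from $o$ to $go$ in the graph. It is subadditive, and it vanishes exactly on $F$. We do not claim that it is computable, but it is at most a constant times the word length.

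A \emph{rotation} replaces $g$ by $rg$, where $r\in F_Y$, and where $Y\in\{o,go\}$ or $d_Y(o,go)>\Lambda/20$. The vertex $Y$ lies on a geodesic from $o$ to $go$, so $|rg|\leq|g|$.

\begin{lemma}
\label{lem:rotate}
If $gN=g'N$, then $g$ and $g'$ can be brought to the same element by finitely many rotations.
\end{lemma}

\begin{proof}
Write $g'=ng$ and induct on $c(n)$. If $n$ fixes $go$, then $g\mapsto ng$ is a rotation. Otherwise take $Y$ and $r$ from (d), with $X=go$. Either $Y\in\{o,go,g'o\}$, or one of $d_Y(o,go)$ and $d_Y(o,g'o)$ exceeds $\Lambda/20$. So one of $g'\mapsto rg'$ and $g\mapsto r^{-1}g$ is a rotation. It replaces $n$ by $rn$ or by its conjugate $nr$.
\end{proof}

\begin{lemma}
\label{lem:section}
There is a set $\Sigma$ of coset representatives for $N$, each of minimal length in its coset, such that the representative of $gN$ is computable from $g$. It contains $h^m$ for every $m\in\mathbb Z$, and $|h^m|=|m|$. Moreover $b\notin N$ and $|b|=1$ for every $b\in B$.
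\end{lemma}

\begin{proof}
Consider a path $o=Y_0,\dots,Y_l$. At an interior vertex $Y_i$, the \emph{angle} is $d_{Y_i}(Y_{i-1},Y_{i+1})$, and the \emph{turned angles} are the numbers $d_{Y_i}(Y_{i-1},rY_{i+1})$ for $r\in F_{Y_i}$. If the path is a geodesic, then by (b) the latter differs from $d_{Y_i}(o,rY_l)$ by at most $2C$. To \emph{bend} the path at $Y_i$ is to apply $r$ to the part after $Y_i$. This preserves the other angles, and the set of turned angles at each vertex.

Call a geodesic \emph{rigid} if at each interior vertex either the angle is at most $\Lambda/20-2C$, or all turned angles exceed $3C$. Suppose that a rigid geodesic ends at $go$. A rotation of $g$ about a vertex other than $o$ and $go$ bends it at a vertex $Y_i$ of the second kind. Then $d_{Y_i}(o,rgo)>C$, so by (b) the bent path is a geodesic, and it is again rigid. Rotations about $o$ or $go$ also preserve rigidity and length. Hence no sequence of rotations changes $|g|$. By Lemma \ref{lem:rotate}, $g$ has minimal length in $gN$.

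For $b\in B$, the edge from $o$ to $bo$ given by (a) is rigid, so $b\notin N$. All turned angles of the path $o,ho,\dots,h^mo$ are at least $\Lambda$. By (b) and induction it is a rigid geodesic, and the same holds for negative powers.

Call a vertex $X$ \emph{reduced} if $d_Y(o,rX)>5C$ for all $Y\neq o,X$ and $r\in F_Y\setminus\{1\}$. Every geodesic from $o$ to a reduced vertex is rigid. If the inequality fails for some $Y$ and $r$, then $d_Y(o,X)\geq\Lambda-5C$. This leaves a computable finite list of cosets $Y$, and for each of them a computable finite list of elements $r$. So being reduced is decidable.

Every $N$-orbit contains a reduced vertex. Indeed, take a shortest path from $o$ to the orbit, and bend it so that each angle is the smallest turned angle at its vertex. It remains a geodesic. If its endpoint were not reduced, some interior vertex would have angle at least $\Lambda-7C$ and a turned angle at most $7C$, which is absurd.

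Since $N$ is recursively enumerable, we can find in any coset an element $g$ with $go$ reduced. The coset is trivial exactly when $g\in F$, so $G/N$ has solvable word problem. A coset $gN$ can contain $h^m$ only if $|m|\leq|g|$, so we can decide whether it contains a power of $h$. If it does, we choose that power. Otherwise we choose its first element $g$, in a fixed enumeration of $G$, with $go$ reduced.
\end{proof}

\subsection{Normal Form Theorem}

Let $\omega$ be the augmentation ideal of $kF$. An \emph{alternating product} is an expression
\[\sigma_0a_1\sigma_1\cdots a_m\sigma_m,\qquad m\geq0,\quad a_i\in\omega,\quad\sigma_i\in\Sigma,\quad\sigma_i\neq1\text{ for }0<i<m.\]
Its \emph{weight} is $\sum|\sigma_i|$. It is important that the $a_i$ are taken in $\omega$, and not in $F$.

\begin{theorem}
\label{thm:nf}
The alternating products with all $a_i$ in a fixed basis of $\omega$ form a basis of $kG$. Every $g\in G$ is a sum of such products of weight at most $|g|$.
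\end{theorem}

\begin{proof}
Let $V_l$ be the span of the products of weight at most $l$. Then $V_l\,\omega\,V_{l'}\subset V_{l+l'}$, and in particular $FV_lF=V_l$. We show by induction on $l$ that $|g|\leq l$ implies $g\in V_l$. Consider a rotation $g\mapsto rg$ about $Y$, where $|g|\leq l$. If $Y\in\{o,go\}$, then $rg\in FgF$. Otherwise write $Y=yo$ and $r=yfy^{-1}$. Then
\[rg-g=y(f-1)(y^{-1}g),\qquad |y|+|y^{-1}g|=|g|,\]
and both lengths on the left are positive. So $rg-g\in V_l$ by induction. In all cases, $g\in V_l$ if and only if $rg\in V_l$. The representative of $gN$ has length at most $l$ and lies in $V_l$, so Lemma \ref{lem:rotate} gives $g\in V_l$.

For independence, let $I$ be the kernel of $kG\to k[G/N]$. For $q\in G/N$, let $\zeta_{j,q}\in I/I^2$ be the class of $g(W_j-1)g^{-1}$, which is the same for all $g\in q$. By (c), the group $N$ has a free basis made of one conjugate of each $W_j$ for each $q$. By the Magnus expansion, the elements
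\[\zeta_{j_1,q_1}\cdots\zeta_{j_d,q_d}\,q\qquad(q_1,\dots,q_d,q\in G/N)\]
form a basis of $I^d/I^{d+1}$. Likewise the monomials of degree $d$ in the $W_j-1$ form a basis of $\omega^d/\omega^{d+1}$, and $\bigcap_d\omega^d=0$. The alternating products in which the $a_i$ are such monomials, of total degree $d$, map bijectively onto the displayed basis: the factors $a_i$ correspond to the maximal runs of equal indices among $q_1,\dots,q_d$. Filter the space of formal alternating products, multilinear in the $a_i$, using the powers of $\omega$. This filtration is separated, and the map to $kG$ is injective on the associated graded spaces. Hence it is injective.
\end{proof}

\section{Simple algebras}
\label{s:algebra}

\begin{theorem}
\label{thm:algebra}
Let $G,H,B$ be as in Lemma \ref{lem:thin}, and let $L$ be a finitely generated group with solvable word problem. Then $kG$ has a non-zero finitely presented quotient $R$ with the following properties.
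\begin{enumerate}
\item[(R1)] Given non-zero $a_1,\dots,a_m\in R$, there is $y\in R$ such that every $a_iy$ is left invertible. The centre of $R$ is $k$.
\item[(R2)] There are $s_0,s_1,t_0,t_1\in R$ and an algebra endomorphism $a\mapsto a^\infty$ such that
\[t_is_j=\delta_{ij},\qquad s_0t_0+s_1t_1=1,\qquad a^\infty=s_0at_0+s_1a^\infty t_1.\]
\item[(R3)] For some idempotent $\eps\neq0,1$, the image of $H$ contains $1+\eps R(1-\eps)$ and $1+(1-\eps)R\eps$.
\item[(R4)] $L$ embeds in $R^\times$, and no element of $B$ maps to $1$.
\end{enumerate}
\end{theorem}

We define $R$ by rewriting rules $u\to p$, where $u$ is a word and $p$ is a polynomial in an infinite alphabet. A word is \emph{irreducible} if it contains no left-hand side. An \emph{ambiguity} is a word covered by two distinct occurrences of left-hand sides that share a letter. Suppose that reduction decreases words for a well-founded partial order compatible with concatenation. An ambiguity $w$ is \emph{resolvable} if the difference of its two reductions lies in the span of the elements $x(u-p)y$ with $xuy<w$. This holds if the two can be further reduced, term by term, to the same polynomial. By the Diamond Lemma \cite[Theorem 1.2]{bergman}, all ambiguities are resolvable if and only if the irreducible words form a basis of the algebra presented by the rules. In that case every polynomial has a unique irreducible reduction.

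\subsection{The rules}

There are six families of rules. The last one depends on an integer $\kappa$, to be chosen later. Each letter has a weight in $\mathbb N$, and weights add along words.

\paragraph{I. The group $G$.}
Let $F'=\br{W_1,W_2}$. Define $\rho\colon kF\to M_3(k)\times kF'$ by $W_j\mapsto(1,W_j)$ for $j=1,2$, and by sending $W_3,W_4$ to generators of $\GL_3(k)\times\{1\}$. Then $\ker\rho\subset\omega$, and $J=\rho(\omega)$ is the product of $M_3(k)$ with the augmentation ideal of $kF'$. We introduce \emph{$J$-letters}, of weight $0$, for the matrix units and the elements
\[e=e_{11},\quad p_i=e_{i1},\quad q_i=e_{1i}\quad(i=2,3),\qquad z_j=W_j-1,\quad y_j=W_j^{-1}-1\quad(j=1,2).\]
Each product of two matrix letters, other than $p_iq_j$, is rewritten as its value, which is a letter or $0$. Each product of a matrix letter with $z_j$ or $y_j$, in either order, is rewritten as $0$. Finally $z_jy_j\to z_j+y_j$ and $y_jz_j\to z_j+y_j$. The non-empty irreducible words in the $J$-letters form a basis of $J$.

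Add a \emph{group letter} $[\sigma]$, of weight $|\sigma|\geq1$, for each $\sigma\in\Sigma\setminus\{1\}$. Let $R_0$ be the quotient of $kG$ by the ideal generated by $\ker\rho$. By Theorem \ref{thm:nf}, this ideal is spanned by the alternating products with some $a_i$ in $\ker\rho$. So $R_0$ has a basis made of the words that contain none of the above left-hand sides and no two adjacent group letters. Let $\hat g$ be the expression of $g\in G$ in this basis. Its words have weight at most $|g|$, and it can be computed by searching for an expansion of $g$ in $kG$. We add the rules
\[[\sigma][\sigma']\to\widehat{\sigma\sigma'}.\]

\paragraph{II. Surjectivity.}
Put $\eps=e+p_2q_2+p_3q_3$ and $\bar\eps=1-\eps$. Let $w_2,w_3,\dots$ be a list, with repetitions, of all words in the whole alphabet, such that $w_m$ has weight less than $m$. For $m\geq2$ add the rules
\begin{align*}
q_3[h^m]p_2&\to0,& q_3[h^m]z_2&\to ew_m\bar\eps,& q_3[h^m]y_2&\to ew_m\bar\eps(1+y_2),\\
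q_3[h^{-m}]p_2&\to e,& z_1[h^m]p_2&\to\bar\eps w_me,& y_1[h^m]p_2&\to(1+y_1)\bar\eps w_me.
\end{align*}

\paragraph{III. The group $L$.}
Add a letter $\{l\}$ of weight $1$ for each $l\in L\setminus\{1\}$, and the rules $\{l\}\{l'\}\to\{ll'\}$, where $\{1\}=1$.

\paragraph{IV. Simplicity.}
For each finite set $U$ of irreducible words and each $u\in U$, add letters $P_{U,u}$ and $Q_U$ of weight $1$. Add the rules
\[P_{U,u}\,u'\,Q_U\to\delta_{u,u'}\qquad(u,u'\in U).\]

\paragraph{V. Infinite sums.}
Add letters $s_0,t_0$ of weight $1$ and $s_1,t_1$ of weight $2$. For each non-empty irreducible word $b$, add a letter $\br b$ whose weight is that of $b$ plus $1$. Set $\br1=1$, and extend the notation linearly. Let $\overline w$ be the irreducible polynomial obtained from a word $w$ by a fixed reduction strategy. The rules are
\begin{gather*}
\br b\br c\to\br{\overline{bc}},\qquad t_is_j\to\delta_{ij},\qquad s_1\br bt_1\to\br b+s_0bt_0,\\
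t_0\br b\to bt_0,\qquad t_1\br b\to\br bt_1,\qquad\br bs_0\to s_0b,\qquad\br bs_1\to s_1\br b.
\end{gather*}
The word $b$ may be empty in the third rule, and only there.

\paragraph{VI. Finite presentation.}
Let $X$ be a finite set that generates $G$ as a monoid. Extend $x\mapsto\hat x$ to a homomorphism $f\mapsto\hat f$ from the free algebra $k\br X$ to the free algebra on our alphabet. Let $(E_\kappa)_{\kappa\in\mathbb N}$ be a standard enumeration of the recursively enumerable subsets of $k\br X$.

Fix a one-tape Turing machine that, on input $\kappa$, runs forever and displays exactly the elements of $E_\kappa$, in the following sense. Configurations are words in a finite alphabet $\mathcal C$, where the scanned cell also records the state. The alphabet contains a blank $\square$, symbols $!$ and $\sharp$, and a copy $\underline x$ of each $x\in X$. The symbol $!$ occurs at most once in a configuration of the run, and it then starts a subword $!\,\sharp\underline u_1\cdots\sharp\underline u_m\square$, where the $u_j$ are words in $X$. Such a configuration \emph{displays} $u_1+\dots+u_m$.

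One step of the machine replaces each cell $b$, with neighbours $a$ and $c$, by a symbol $\Phi(a,b,c)$. Let $D_0$ be the initial configuration for $\kappa$, with a blank at each end. Let $D_i$ be the configuration at time $i$, on a portion of tape that grows by one cell on each side at each step.

Choose $M>\max_{x\in X}|x|$. Add the letters of $\mathcal C$, of weight $M$; a \emph{head} $(a,b)$ of weight $3M$ for all $a,b\in\mathcal C$; a letter $\alpha$ of weight $4M$; and letters $\beta,\lend,\rend,r_0,r_1,r_2,r_3$ of weight $1$. The rules
\[(a,b)\,c\to\Phi(a,b,c)\,(b,c),\qquad(a,b)\,\rend\to\Phi(a,b,\square)\,\Phi(b,\square,\square)\,\rend\]
run the machine: they reduce $(\square,\square)D_i\rend$ to $D_{i+1}\rend$. The next rules, where $c\in\mathcal C$ and $x\in X$, read the display:
\begin{align*}
r_0c&\to r_0\quad(c\neq{!}),&r_0{!}&\to r_1,&r_0\rend&\to0,\\
r_1\underline x&\to r_1,&r_1\sharp&\to r_1+r_2,&r_1\square&\to0,\\
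r_2\underline x&\to\hat x\,r_2,&r_2\sharp&\to r_3,&r_2\square&\to r_3,\\
r_3c&\to r_3,&r_3\rend&\to1.
\end{align*}
They reduce $r_0D_i\rend$ to $\hat f$ if $D_i$ displays $f$, and to $0$ if it displays nothing. Finally, add
\[\alpha\beta\to\beta\,(\square,\square),\qquad\lend\beta\to r_0,\qquad\beta D_i\rend\to0\quad(i\geq0).\]

\subsection{Termination and confluence}

\begin{lemma}
\label{lem:terminate}
For every $\kappa$ the rules are well defined, and they decrease words for a well-founded order compatible with concatenation. The alphabet and the rules can be taken to be computable, uniformly in $\kappa$.
\end{lemma}

\begin{proof}
The letters $\br b$, $P_{U,u}$ and $Q_U$ are introduced in stages, starting from all other letters at stage $0$. At each stage we add those that refer to irreducible words in the earlier letters. Every new left-hand side contains a new letter, so irreducible words stay irreducible. This defines the alphabet and the left-hand sides. Both are decidable, by recursion on the stage; for $\beta D_i\rend$, note that the length of $D_i$ determines $i$. Weights have computable upper bounds, so the list $(w_m)$ can be chosen computable.

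Give rank $2$ to $t_1$ and to the heads, rank $1$ to the letters $\br b$, and rank $0$ to all other letters. Compare words first by weight, then by the number of pairs of adjacent group letters, then by length, and then lexicographically by ranks. This comparison is well founded. The only rules that may fail to decrease the weight are the following.
\begin{itemize}
\item The rules for $[\sigma][\sigma']$. A word of the same weight on the right is non-empty and has no adjacent group letters, so the number of adjacent pairs drops in any context.
\item The rules among $J$-letters. They preserve the number of adjacent pairs and decrease the length.
\item The rules for $t_1\br b$, $\br bs_1$ and $(a,b)c$. They preserve the first three quantities and decrease the last.
\end{itemize}
So we may declare $w<w'$ when $xwy$ is smaller than $xw'y$ for all words $x,y$.

The word $bc$ has smaller weight than $\br b\br c$. By induction on the weight, $\overline{bc}$ is therefore well defined and computable.
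\end{proof}

The set of $f\in k\br X$ such that $\hat f$ can be reduced to $0$ is thus recursively enumerable, uniformly in $\kappa$. By Kleene's recursion theorem, we can fix $\kappa$ so that
\begin{equation}
\label{eq:kleene}
E_\kappa=\{f\in k\br X:\hat f\text{ can be reduced to $0$ by the rules for }\kappa\}.
\end{equation}

\begin{lemma}
\label{lem:confluent}
For this value of $\kappa$, all ambiguities are resolvable.
\end{lemma}

\begin{proof}
We induct on the weight of the ambiguity. By the proof of the Diamond Lemma, we may assume that all words of smaller weight have a unique irreducible reduction.

Family IV takes part in no ambiguity. A left-hand side from another family that meets $P_{U,u}u'Q_U$ would lie inside the irreducible word $u'$. If two left-hand sides from IV meet, let $P_{U,u}u'Q_U$ be one whose stage is largest. Its end letters cannot be interior letters of the other one, as those have earlier stages. So the other one either coincides with it or lies inside $u'$.

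The left-hand sides of the remaining families use disjoint sets of letters, except for I and II. Ambiguities within I are resolvable, since its rules hold in $R_0$ and its irreducible words are independent there. The same applies to III and $kL$.

The left-hand sides in II begin with $q_3,z_1$ or $y_1$, and end with $p_2,z_2$ or $y_2$. So they overlap only with rules among $J$-letters. We treat the left end, the right end being symmetric. If $xq_3$ is a left-hand side, then $xq_3$ and $xe$ reduce to $q_3$ and $e$ when $x=e$, and both reduce to $0$ otherwise. This resolves the overlap, since the relevant right-hand sides are $0$ or begin with $e$. If $x$ is a matrix letter, then $xz_1$, $xy_1$ and $x\bar\eps$ all reduce to $0$. Finally, $y_1z_1[h^m]p_2$ and $z_1y_1[h^m]p_2$ reduce to $y_1\bar\eps w_me$ in both ways.

Up to exchanging left with right and $s_i$ with $t_i$, the ambiguities in V are as follows. In each case both reductions lead to the stated value; the first case uses the induction hypothesis.
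\begin{align*}
\br b\br c\br d&\leadsto\br{\overline{bcd}},&t_i\br bs_j&\leadsto0\quad(i\neq j),\\
t_0\br b\br c&\leadsto\overline{bc}\,t_0,&t_0\br bs_0&\leadsto b,\\
t_1\br b\br c&\leadsto\br{\overline{bc}}t_1,&t_1\br bs_1&\leadsto\br b,\\
\br cs_1\br bt_1&\leadsto\br{\overline{cb}}+s_0\,\overline{cb}\,t_0,&t_is_1\br bt_1&\leadsto\delta_{i1}\br bt_1.
\end{align*}

The ambiguities in VI are $\alpha\beta D_i\rend$ and $\lend\beta D_i\rend$. One reduction of each is $0$. The other reduction of the first leads to $\beta D_{i+1}\rend$, and then to $0$. The other reduction of the second is $r_0D_i\rend$. It leads to $0$, or to $\hat f$ with $f\in E_\kappa$, and then to $0$ by \eqref{eq:kleene}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:algebra}]
Let $R$ be the algebra presented by the rules. The irreducible words form a basis of $R$, and family I gives a homomorphism $kG\to R_0\to R$.

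For (R1), let $U$ contain the empty word and the supports of the $a_i$. If $u$ is in the support of $a_i$, then $P_{U,u}a_iQ_U=1$. If $a_i$ is central and $u$ is non-empty, the same element equals $a_iP_{U,u}Q_U=0$. So the centre is $k$. For (R2), set $a^\infty=\br a$. For (R4), the letters $\{l\}$ are irreducible, so $L$ embeds. If $b\in B$, the words of $\hat b$ have weight at most $1$, so no rule of II applies to them and $\hat b$ is irreducible. It differs from $1$, because $b\notin N$ and $R_0$ maps onto $k[G/N]$.

We prove (R3). The idempotent $\eps$ is not $0$ or $1$, as its expression is irreducible. Let $\bar H$ be the image of $H$, and put $x=p_2q_3$, $g=h^m$ and $x'=g^{-1}xg$, where $m\geq2$. Both $1+x$ and $1+x'$ lie in $\bar H$. The first column of II gives $xgx=0$ and $xg^{-1}x=x$. Hence $x^2=x'^2=x'x=0$, and
\[(1+x)(1+x')(1+x)^{-1}(1+x')^{-1}=1+xx'=1+xg.\]
So $\bar H$ contains $1+xg$, and its conjugate $1+gx$. Since $W_2x=x=xW_1$, it contains their conjugates $1+xgW_2$ and $1+W_1gx$. Multiplying, we find that it contains
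\[1+xgz_2=1+p_2w_m\bar\eps\qquad\text{and}\qquad1+z_1gx=1+\bar\eps w_mq_3.\]
The words $w_m$ span $R$, so $\bar H$ contains $1+p_2R\bar\eps$ and $1+\bar\eps Rq_3$. Conjugating by the permutation matrices in $\GL_3(k)<\bar H$ and taking products gives (R3).

In particular, the image of $kG$ contains $\eps R\bar\eps$ and $\bar\eps R\eps$. By (R1) the algebra $R$ is simple, so products of elements of these two sets span $\eps R\eps$ and $\bar\eps R\bar\eps$. Hence $kG\to R$ is onto.

It remains to give a finite presentation. Let $\tilde R$ be generated by $X$ and the finitely many letters introduced in VI. As relations take the rules of VI, with $x$ in place of $\hat x$, but omitting $\beta D_i\rend=0$ for $i\geq1$. For each letter introduced in VI, add one relation valid in $R$ that expresses it as a polynomial in $X$. Then $\tilde R$ is finitely presented, is generated by $X$, and maps onto $R$. Suppose that $f\in k\br X$ vanishes in $R$. By \eqref{eq:kleene}, some $D_i$ displays $f$. So in $\tilde R$ we have
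\[f=r_0D_i\rend=\lend\beta D_i\rend=\lend\alpha^i\beta D_0\rend=0.\]
Therefore $\tilde R\cong R$.
\end{proof}

\section{Groups of units}
\label{s:units}

In this section $R$ is a non-zero $k$-algebra satisfying (R1) and (R2). By (R2) we have $R\cong R^n$ as right modules, so $R^\times\cong\GL_n(R)$ for all $n\geq1$. Let $\El_n(R)$ be the subgroup generated by the elementary matrices $e_{ij}(a)$, and let $e_1,\dots,e_n$ be the standard columns.

We will often use that, for $n\geq2$, \emph{a column with a left invertible entry lies in $\El_n(R)e_1$}. Indeed, row operations use that entry to create a $1$ in another position, and then use this $1$ to clear the rest. The same holds for rows with a right invertible entry. We also need the matrices
\begin{equation}
\label{eq:compress}
m_i=\begin{pmatrix}s_i&s_{1-i}t_i\\0&t_{1-i}\end{pmatrix},\qquad m_i^{-1}=\begin{pmatrix}t_i&0\\s_it_{1-i}&s_{1-i}\end{pmatrix}\qquad(i=0,1).
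\end{equation}
The first lemma follows standard arguments for purely infinite simple rings \cite{AGP}.

\begin{lemma}
\label{lem:GE}
We have $\GL_n(R)=\El_n(R)$ for $n\geq2$. If $\eps\neq0,1$ is an idempotent, then $1+\eps R(1-\eps)$ and $1+(1-\eps)R\eps$ generate $R^\times$.
\end{lemma}

\begin{proof}
Let $g\in\GL_n(R)$. By (R1), some entry satisfies $xg_{ij}y=1$. Choose $A,A'\in\El_n(R)$ with $e_1^TA=xe_i^T$ and $A'e_1=e_jy$. Then $AgA'$ has top left entry $1$, and we can clear its first row and column. By induction, $\GL_n(R)$ is generated by $\El_n(R)$ and the diagonal matrices. The latter normalize $\El_n(R)$, so this subgroup is normal. The class $[u]$ of a diagonal matrix with a single entry $u\neq1$ does not depend on the position of that entry. Hence the quotient is abelian.

By \eqref{eq:compress}, $m_i$ conjugates $\operatorname{diag}(u,1)$ to $\operatorname{diag}(s_iut_i+s_{1-i}t_{1-i},1)$. Since
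\[u^\infty=(s_0ut_0+s_1t_1)(s_1u^\infty t_1+s_0t_0),\]
we get $[u^\infty]=[u][u^\infty]$. So $[u]=1$, proving the first claim.

For an idempotent $p$, (R2) gives $p^\infty R\cong pR\oplus p^\infty R$. Adding a complement, we get $R\cong pR\oplus R$. If $\eps\neq0$, then (R1) shows that $\eps R\cong R\oplus pR$ for some $p$, so $\eps R\cong R$. Likewise $(1-\eps)R\cong R$. This gives an isomorphism $R\cong M_2(R)$ taking $\eps$ to $e_{11}$, and the second claim follows from the first.
\end{proof}

A \emph{frame} is a tuple formed by the first few columns of a matrix in $\GL_4(R)$.

\begin{lemma}
\label{lem:simple}
The group $\GL_4(R)$ is simple.
\end{lemma}

\begin{proof}
Let $g\neq1$ lie in a normal subgroup $K$. If $gv\in vR$ for all $v=e_i$ and $v=e_i+e_ja$ with $i\neq j$, then $g$ is a central scalar, contrary to (R1). So after conjugation $ge_1$ has a non-zero entry $a$ below the first. Choose $y$ with $ay$ left invertible. Some matrix fixing $e_1$ takes the pair $(e_1y,ge_1y)$ to $(e_1y,e_2)$. As $y$ is left invertible, row operations in coordinates $1$ and $3$ take this pair to $(e_1,e_2)$. So after a further conjugation, $ge_1=e_2$.

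Now $K$ contains $g'=e_{13}(1)\,g\,e_{13}(1)\,g^{-1}=1+e_1e_3^T+e_2e_3^Tg^{-1}$. With $b=e_3^Tg^{-1}e_3$, it also contains
\[g'e_{34}(1)g'^{-1}e_{34}(1)=1+(e_1+e_2b)e_4^T.\]
This is a conjugate of $e_{14}(1)$, whose normal closure contains $\El_4(R)$.
\end{proof}

The Steinberg group $\St_n(R)$, for $n\geq3$, has generators $x_{ij}(a)$ with $i\neq j$ and $a\in R$. They are additive in $a$, and satisfy $[x_{ij}(a),x_{jl}(b)]=x_{il}(ab)$ for $i\neq l$, and $[x_{ij}(a),x_{ml}(b)]=1$ for $j\neq m$, $i\neq l$.

\begin{proposition}
\label{prop:steinberg}
The map $\St_4(R)\to\GL_4(R)$, $x_{ij}(a)\mapsto e_{ij}(a)$, is an isomorphism.
\end{proposition}

\begin{proof}
The generators with a given row index $j$ generate a subgroup that injects into $\GL_4(R)$, and this subgroup is normalized by the generators that do not involve $j$. The same holds for columns. So conjugations of this kind can be computed with matrices. Let $K$ be the kernel of the map, and let $P$ be generated by the $x_{ij}(a)$ with $j\neq1$.

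\medskip
\emph{Step 1: $K\cap P=1$.} Index $\St_3(R)$ by $\{2,3,4\}$. An element of $P$ is a product of an element of the first row subgroup and an element from $\St_3(R)$. So it suffices to show that every $g$ in the kernel of $\St_3(R)\to\GL_3(R)$ has trivial image $\bar g$ in $\St_4(R)$. The element $\bar g$ centralizes the first row and column subgroups, so it is central.

The non-unital homomorphisms $a\mapsto s_iat_i$ induce endomorphisms $\iota_0,\iota_1$ of $\St_3(R)$. Their images commute. This is immediate from the relations except for opposite pairs of indices, where we first write $x_{ji}(s_1bt_1)=[x_{jl}(s_1bt_1),x_{li}(s_1t_1)]$. Hence the endomorphism induced by $a\mapsto a^\infty$ satisfies
\begin{equation}
\label{eq:swindle}
g^\infty=\iota_0(g)\,\iota_1(g^\infty).
\end{equation}
For $j\in\{2,3,4\}$, Lemma \ref{lem:GE} lets us lift the matrix $m_i$, placed in coordinates $(j,1)$, to a product of generators $x_{j1}(\cdot)$ and $x_{1j}(\cdot)$. For $l\neq1,j$, conjugation by this lift sends $x_{jl}(a)$ to $x_{jl}(s_ia)$ and $x_{lj}(a)$ to $x_{lj}(at_i)$. It fixes the generators that involve neither $1$ nor $j$. So the product of the three lifts conjugates $\bar g$ to $\overline{\iota_i(g)}$, and these elements are equal by centrality. The same applies to $g^\infty$. Now \eqref{eq:swindle} gives $\overline{g^\infty}=\bar g\,\overline{g^\infty}$, so $\bar g=1$.

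\medskip
\emph{Step 2: $K<P$.} Let $P_2<P$ be generated by the $x_{ij}(a)$ with $j\geq3$. By Lemma \ref{lem:GE} it maps onto the stabilizer of $(e_1,e_2)$. Put $w=x_{12}(1)x_{21}(1)x_{12}(1)$ and $w'=x_{23}(1)x_{32}(1)x_{23}(1)$. These are involutions, and $w$ normalizes $P_2$.

Consider the graph with vertex set $\St_4(R)/P$ whose edges are the translates of $\{P,wP\}$. It is connected, since $P$ and $w$ generate $\St_4(R)$. Label the vertex $gP$ by the column $ge_1$. The labels at the ends of an edge form a frame. We note two properties.
\begin{enumerate}[(i)]
\item \emph{Distinct neighbours of a vertex have distinct labels.} If $p\in P$ and $pwP$ has label $e_2$, then $p$ fixes $e_1$ and $e_2$. By Step 1 we have $p\in P_2$, so $pwP=wP$.
\item \emph{If a column $v$ extends the labels of an edge to a frame, then the ends have a common neighbour labelled $v$.} Translating, and then using $P_2$, we may assume that the edge is $\{P,wP\}$ and that $v=e_3$. The vertex $w'wP$ has label $e_3$ and is adjacent to $P$. It is fixed by $w$, because $(w'w)^{-1}w(w'w)=w'\in P$. So it is adjacent to $wP$.
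\end{enumerate}

Let $g\in K$, and choose a path from $P$ to $gP$. Let $(g_ie_1,g_ie_2)$ be the frames of its edges. Choose a column $c$ that generates $R^4$ as a right module. Each $g_i^{-1}c$ has a non-zero entry in position $3$ or $4$. By (R1) there is $y$ such that each $g_i^{-1}cy$ has a left invertible entry there. Row operations fixing $e_1$ and $e_2$ take this column to $e_3$. So $v=cy$ extends all the frames along the path.

By (ii), each edge of the path has a common neighbour labelled $v$. By (i), these neighbours coincide. Thus $P$ and $gP$ are neighbours of one vertex, and both have label $e_1$. By (i) again, $g\in P$.
\end{proof}

We can now prove Theorem \ref{intro:general}, in a more precise form.

\begin{theorem}
\label{thm:general}
Let $G$ be a finitely generated group with a computable projection onto a free subgroup $H$ of rank $2$. Let $B\subset G\setminus\{1\}$ be finite, and let $L$ be a finitely generated group with solvable word problem. There is a quotient $S$ of $G$ such that:
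\begin{itemize}
\item $S$ is finitely presented, infinite and simple, and has property (T);
\item $H$ maps onto $S$, so that $S$ is $2$-generated;
\item $L$ embeds in $S$, and no element of $B$ maps to $1$.
\end{itemize}
\end{theorem}

\begin{proof}
Take $R$ from Theorem \ref{thm:algebra} and let $S=R^\times$. By (R3) and Lemma \ref{lem:GE}, $H$ maps onto $S$. We have $S\cong\El_4(R)\cong\St_4(R)$. This group is simple by Lemma \ref{lem:simple}, and infinite since $R\cong R^2$. The group $\St_n(R)$ is finitely presented whenever $n\geq4$ and $R$ is a finitely presented ring \cite{KM}. The group $\El_n(R)$ has property (T) whenever $n\geq3$ and $R$ is a finitely generated ring \cite[Theorem 1.1]{EJ}. The last item is (R4).
\end{proof}

\section{Simple characteristic quotients}

It remains to find computable projections in automorphism groups. We identify a centreless group with its group of inner automorphisms.

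\subsection{Free groups}

The next proof follows the strategy of \cite{GH}, with a subgroup of rank $2$ in place of a cyclic one, and with estimates that make (P2) effective.

\begin{proposition}
\label{prop:autfn}
For $n\geq2$, the group $\Aut(F_n)$ has a computable projection onto a free subgroup of rank $2$.
\end{proposition}

\begin{proof}
Let $T$ be the Cayley tree of $F_n$ for a basis $x_1,\dots,x_n$. Write $\|u\|$ for translation length, and $|A|$ for the diameter of a subtree, with $|\emptyset|=0$. Call a subtree \emph{full} if it is a union of bi-infinite geodesics. The group $\Aut(F_n)$ acts on full subtrees: $\psi A$ is the convex hull of $\psi(\partial A)$. Put
\[\lambda(\psi)=\min_{p}\max_i d(p,\psi(x_i)p)\geq1,\]
where $p$ runs over the vertices. This depends only on the outer class of $\psi$.

There is a $\psi$-equivariant $\lambda(\psi)$-Lipschitz map $f\colon T\to T$. By bounded cancellation \cite[Lemma 3.1]{BFH}, $f([x,y])$ lies within $n\lambda(\psi)$ of $[f(x),f(y)]$. So if $A$ is full, then $f(A)$ contains $\psi A$ and lies within $n\lambda(\psi)$ of it. For full subtrees $A,A'$ we deduce that
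\begin{align}
|\psi A\cap\psi A'|&\leq\lambda(\psi)\big(|A\cap A'|+2n\big),\label{eq:upper}\\
|\psi A\cap\psi A'|&\geq d(f(x),f(y))-2n\lambda(\psi)\qquad\text{for }x,y\in A\cap A'.\label{eq:lower}
\end{align}
For \eqref{eq:upper}, write a point of $\psi A\cap\psi A'$ as $f(x)=f(x')$, with $x\in A$ and $x'\in A'$. All of $f([x,x'])$ lies within $n\lambda(\psi)$ of this point. The segment $[x,x']$ meets $A\cap A'$, or contains the bridge between $A$ and $A'$ if they are disjoint.

\medskip
\emph{A filling element.} The group $\Aut(F_n)$ is acylindrically hyperbolic with no non-trivial finite normal subgroup \cite{GH}. By \cite[Lemma 2.6]{CFF} and \cite[Corollary 5.7]{hull}, its normal subgroup $F_n$ contains an element $g\neq1$ such that every automorphism sending $g$ to $g^{\pm1}$ lies in $\br g$. An element with infinite cyclic stabilizer in $\Aut(F_n)$ has positive translation length in every very small $F_n$-tree \cite{solie}. The projectivized space of these trees is compact. Moreover $\lambda(\psi)$ is at most a constant times the largest of the numbers $\|\psi(x_i)\|$ and $\|\psi(x_ix_j)\|$. Hence there is $c>0$ with $\|\psi(g)\|\geq c\lambda(\psi)$ for all $\psi$.

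A \emph{$g$-line} is the axis of a conjugate of $g$. If $A\cap A'$ contains a segment of a $g$-line of length $m\|g\|$, with $m\in\mathbb N$, then \eqref{eq:lower} gives
\begin{equation}
\label{eq:persist}
|\psi A\cap\psi A'|\geq(m-2n/c)\,\|\psi(g)\|.
\end{equation}
We claim that there is $D$ such that, if $\ell,\ell'$ are $g$-lines with $|\ell\cap\psi\ell'|\geq D$, then $\psi$ is inner. If $D$ is large, then $|\psi^{-1}\ell\cap\ell'|$ is large by \eqref{eq:persist}. Applying \eqref{eq:persist} again, we get $|\ell\cap\psi\ell'|>2\|\psi(g)\|$. With $D>2\|g\|$, the axes $\ell$ and $\psi\ell'$ overlap in more than the sum of their translation lengths, so they coincide. Thus $\psi(g)$ is conjugate to $g^{\pm1}$, and $\psi$ is inner.

\medskip
\emph{The subgroup.} Choose a conjugate $g'$ of $g$ whose axis is disjoint from that of $g$, and a large integer $M$. By \cite[Theorem C]{kapovich}, $\br{g^M,g'^M}$ contains a subgroup $H$ of rank $2$ that is malnormal in $F_n$. From now on $A$ is the minimal subtree of $H$. Every line in $A$ consists of pieces of $g$-lines of length at least $M\|g\|$, separated by segments whose length does not depend on $M$.

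A segment $[x,y]\subset A$ therefore contains linearly many non-overlapping pieces of $g$-lines of length $M\|g\|$. The map $f$ sends the ends of each piece at least $Mc\lambda(\psi)$ apart. By bounded cancellation, each subdivision point causes a loss of at most $2n\lambda(\psi)$ in $d(f(x),f(y))$. If $Mc\geq4n+1$, then \eqref{eq:lower} gives a constant $C_1$ such that, for all $\psi$ and all full $A'$,
\begin{equation}
\label{eq:stretch}
|\psi A\cap\psi A'|\geq\lambda(\psi)\big(|A\cap A'|/C_1-C_1\big).
\end{equation}

Next, there is $\theta_0$ with $|A\cap\psi A|\leq\theta_0$ for all $\psi\notin H$. For inner $\psi$ this follows from malnormality. For any $\psi$, a long enough overlap contains a segment of length $M\|g\|$ of a $g$-line $\ell$. By \eqref{eq:persist} we have $|\psi^{-1}\ell\cap A|\geq M-2n/c$. As $M$ is large, this intersection contains a segment of length $D$ of a $g$-line. So $\psi$ is inner, by the claim.

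\medskip
\emph{The axioms.} For $X=\psi H$ put $A_X=\psi A$ and $\lambda(X)=\lambda(\psi)$. Let $\pi(X)$ be the vertex set of the nearest point projection of $A_X$ to $A$. Then (P0) holds with constant $\theta_0$. If $A_{Y,Z}$ is the convex hull of $A_Y\cup A_Z$, then $d_X(Y,Z)=|A\cap\psi^{-1}A_{Y,Z}|$. By \eqref{eq:upper} and \eqref{eq:stretch},
\begin{equation}
\label{eq:compare}
\lambda(X)\big(d_X(Y,Z)/C_1-C_1\big)\leq|A_X\cap A_{Y,Z}|\leq\lambda(X)\big(d_X(Y,Z)+2n\big).
\end{equation}

For (P1) we may assume that $Y=H$. If $d_H(X,Z)>2\theta_0$, then $\pi(X)$ and $\pi(Z)$ are disjoint, so $A_X\cap A_{H,Z}\subset A_X\cap A$. Then $d_X(H,Z)\leq C_1(\theta_0+C_1)$ by \eqref{eq:compare}.

For (P2), suppose that $d_X(H,Z)>C_1(2\theta_0+4n+1+C_1)$. By \eqref{eq:compare}, $A_X$ meets each of $A$ and $A_Z$ in diameter at most $\lambda(X)(\theta_0+2n)$. It therefore meets the bridge between them in a segment of length at least $\lambda(X)$. This bridge, and $\pi(Z)$, can be computed from Stallings graphs.

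The length of the bridge bounds $\lambda(X)$. So $X=u\psi_0H$, where $u\in F_n$ and $\psi_0$ belongs to a computable finite list. The tree $u\psi_0A$ contains a vertex of the bridge, and $\psi_0(H)$ acts on $\psi_0A$ with a computable finite quotient. This leaves a computable finite list of cosets $u\psi_0(H)$, hence of cosets $X$. Finally, the word problem in $\Aut(F_n)$ and membership in $H$ are decidable.
\end{proof}

\subsection{Surface groups}

\begin{proposition}
\label{prop:mcg}
Let $G$ be the mapping class group, or the extended mapping class group, of an orientable surface of genus at least $2$ with finitely many punctures. If $G$ has no non-trivial finite normal subgroup, then it has a computable projection onto a free subgroup of rank $2$.
\end{proposition}

\begin{proof}
The group $G$ has solvable word problem. It acts acylindrically on the curve graph \cite{bowditch}, where distances are computable \cite{shackleton}. Fix a vertex $o$. There is a free subgroup $H$ of rank $2$ whose orbit map is a quasi-isometric embedding, and such that the sets $Xo$, for distinct $X\in G/H$, have uniformly bounded nearest point projections to one another \cite[Section 6.2]{DGO}, \cite{MS}. Such projections satisfy (P0)--(P2) \cite[Section 4.5]{DGO}.

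Up to bounded error, we may take $\pi(gH)$ to be the set of $u\in H$ that minimize $d(uo,gHo)$. If $u,u'\in H$ minimize $d(uo,gu'o)$, then both points lie uniformly close to a geodesic $[o,go]$. So the word lengths of $u$ and $u'$ are linearly bounded in that of $g$, and $\pi(gH)$ is computable. Membership in $H$ is decidable because $H$ is undistorted.

It remains to show that, for large $\theta$, a coset $Y$ with $d_Y(H,gH)>\theta$ contains an element whose word length is linearly bounded in that of $g$. The geodesic $[o,go]$ passes uniformly close to two far apart points $yo$ and $y'o$, in this order, with $y,y'\in Y$. Thus $[o,yo]$ and $[y'o,go]$ are at distance more than $2$.

For a subsurface $U$, let $\delta_U(g_1,g_2)$ be the distance between the projections to $U$ of the images of a base marking under $g_1$ and $g_2$. If $U$ is proper, then all vertices of one of these two geodesics cut $U$. The bounded geodesic image theorem \cite[Theorem 3.1]{MM} then bounds $\delta_U(1,y)$ or $\delta_U(y',g)$. Moreover $\delta_U(y,y')$ is uniformly bounded, since $H$ is quasi-isometrically embedded in the curve graph \cite{KL}. So $\delta_U(1,y)-\delta_U(1,g)$ is uniformly bounded above. This also holds when $U$ is the whole surface. By the distance formula \cite[Theorem 6.12]{MM}, word length is comparable to the sum of the $\delta_U$ above any large threshold. This gives the required bound for $y$.
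\end{proof}

We are now in a position to prove Theorems \ref{intro:answer} and \ref{intro:strong}.

\begin{theorem}
\label{thm:answer}
Let $\Gamma$ be $F_n$ with $n\geq2$, or the fundamental group of a closed orientable surface of genus at least $2$. Let $\Omega\subset\Gamma$ be finite, and let $L$ be a finitely generated group with solvable word problem. There is a characteristic subgroup $N<\Gamma$ such that:
\begin{itemize}
\item $\Gamma/N$ is finitely presented, infinite and simple;
\item $\Gamma/N$ is $2$-generated and has property (T);
\item $L$ embeds in $\Gamma/N$, and the quotient map is injective on $\Omega$.
\end{itemize}
\end{theorem}

\begin{proof}
In the surface case, $\Aut(\Gamma)$ is the extended mapping class group of the once-punctured surface, by the Dehn--Nielsen--Baer theorem. It has no non-trivial finite normal subgroup; see the proof of \cite[Theorem 4.1]{CFF}. By Propositions \ref{prop:autfn} and \ref{prop:mcg}, Theorem \ref{thm:general} applies to $G=\Aut(\Gamma)$ in both cases.

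We may assume that $\Omega$ has at least two elements. Take $B=\Omega^{-1}\Omega\setminus\{1\}$, and let $G\to S$ be the resulting quotient. The image of $\Gamma$ is a non-trivial normal subgroup of $S$, so it is all of $S$. The kernel $N$ of $\Gamma\to S$ is normal in $\Aut(\Gamma)$, which means that it is characteristic \cite[Lemma 3.1]{CFF}.
\end{proof}

\section{Outlook}

The quotients of \cite{CFF} can be taken torsion-free. Ours contain $\GL_m(\mathbb F_2)$ for every $m$, and hence every finite group.

\begin{question}
Does $F_n$, for $n\geq2$, have a torsion-free finitely presented simple characteristic quotient?
\end{question}

The automorphism group of a non-elementary hyperbolic group is acylindrically hyperbolic \cite{GH}, but we have checked computability only for free groups and surface groups.

\begin{question}
Let $\Gamma$ be a non-elementary torsion-free hyperbolic group. Does $\Aut(\Gamma)$ have a computable projection onto a free subgroup of rank $2$?
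\end{question}

By Theorem \ref{thm:general}, a positive answer would extend Theorem \ref{thm:answer} to all such groups.

\end{document}
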